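\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}
\usepackage[matrix,arrow]{xy}
\usepackage[margin=2cm]{geometry}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}

\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}

\title[Spaces of rational curves on Fano hypersurfaces]{Kodaira dimension of spaces of rational curves\\ on Fano hypersurfaces}
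\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the space of rational curves of any sufficiently large degree on a general hypersurface of degree $d$ in $\Pp^n$ is of general type, provided that $n\ge 8$ and $d+2\le n\le d^2-d-2$. These spaces are known to be rationally connected for $n\ge d^2$. So, for each $n\ge 8$, at most one degree $d\le n-2$ remains undecided.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a general complex hypersurface of degree $d$ in $\Pp^n$, where $2\le d\le n-2$, and let $R_e(X)$ be the open subscheme of the Hilbert scheme of $X$ formed by smooth rational curves of degree $e$. Then $R_e(X)$ is irreducible of dimension $(n+1-d)e+n-4$ by \cite{RiedlYang}. If $n\ge d^2$ and $e\ge 2$, then $R_e(X)$ is rationally connected \cite{HarrisStarr,StarrSimply}. If $d+3\le n\le 2d-1$, then $R_e(X)$ is not uniruled \cite{Beheshti}.

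In \cite{StarrKodaira}, Starr took up the problem of finding the Kodaira dimension of $R_e(X)$. He computed the canonical class of the Kontsevich compactification, and he showed that this class is big for most pairs $(d,e)$ with $d^2>n$. His formula predicts that $R_e(X)$ is of general type when $n\le d^2-2$ and $e\gg 0$. The obstacle is the singularities of the compactification, which are controlled in \cite{StarrKodaira} only for $e\le n-d$.

\begin{remark}
Beheshti also proved that $R_e(X)$ is not uniruled when, roughly, $d\ge e\sqrt n$ \cite{Beheshti}. For a given $X$, this again concerns only finitely many $e$.
\end{remark}

\begin{remark}
For non-uniruledness results on cubic fourfolds and on hypersurfaces of degree $n$, see \cite{deJongStarrCubic} and \cite{BeheshtiStarr}, respectively.
\end{remark}

Thus, for large $e$, the problem was open in the whole range $2d\le n\le d^2-2$. We do not know of any earlier example with $n\ge 2d$ in which $R_e(X)$ is non-uniruled for infinitely many $e$. In this paper, we confirm the prediction up to a term linear in $d$. We prove

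\begin{theorem}
\label{thm:main}
Suppose that $n\ge 8$ and
$$
d+2\le n\le d^2-d-2.
$$
Then there is an integer $e_0$, which depends only on $n$, with the following property: for every $e\ge e_0$ and a general hypersurface $X\subset\Pp^n$ of degree $d$, the variety $R_e(X)$ is of general type.
\end{theorem}

Here, the generality condition depends on $e$, but a very general $X$ works for all $e\ge e_0$ at once. Recall that rational simple connectedness of $X$ requires that the space of rational curves of large degree through two general points be rationally connected. Our theorem shows that the bound $n\ge d^2$ for this property is asymptotically sharp:

\begin{corollary}
\label{cor:pointed}
Let $n$ and $d$ be as in Theorem~\ref{thm:main}, let $X$ be very general, and fix $m\ge 1$. If $e\gg 0$, then every irreducible component of the space of smooth rational curves of degree $e$ through $m$ general points of $X$ is a positive-dimensional variety of general type. In particular, $X$ is not rationally simply connected.
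\end{corollary}

\begin{remark}
\label{remark:gap}
We do not reach the full predicted range: our method says nothing when $d^2-d-1\le n\le d^2-1$. For a given $n$, at most one integer $d$ satisfies these inequalities. Outside this window, for $n\ge 8$, $d\le n-2$ and $e\gg 0$, the variety $R_e(X)$ is either rationally connected or of general type.
\end{remark}

\begin{remark}
Starr's problem was motivated by the search for non-unirational Fano hypersurfaces. Note that Theorem~\ref{thm:main} applies to general quartics in $\Pp^8$, $\Pp^9$, $\Pp^{10}$, which are unirational by a classical theorem of Morin. So, its conclusion is not an obstruction to the unirationality of $X$.
\end{remark}

Let us outline the proof. As in \cite{BeheshtiStarr,Beheshti}, we replace a moving curve $B$ in a smooth projective model of $R_e(X)$ by the corresponding ruled surface:
$$
\xymatrix{
S\ar@{->}[d]_{\pi}\ar@{->}[rr]^{f} && X\\
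B &&}
$$
The normal bundle of $B$ embeds into $\pi_*N$, where $N$ is the normal sheaf of $f$. The Riemann--Roch theorem gives the degree of $\pi_*N$ up to the length of $R^1\pi_*N$, and this length is what the singularities contribute. We bound it globally, without classifying the singular points:
\begin{itemize}
\item a Bogomolov-type inequality for the Gauss map of $X$ bounds the contribution of the quotients of $N$ that are only slightly negative on the fibers of $\pi$,
\item since $X$ is very general, a more negative quotient of $N$ forces $f^*\Omega_{\Pp^n}$ to be unstable on the same fiber, so the corresponding inequality for the embedding $X\subset\Pp^n$ bounds its contribution.
\end{itemize}
The second step rests on the variational method of Clemens, Ein and Voisin \cite{Clemens,Ein,Voisin}.

\subsection*{Structure of the paper}
Section~\ref{sec:ruled} contains numerical results about sheaves on ruled surfaces. In Section~\ref{sec:estimate}, we use them to bound the degree of $\pi_*N$. In Section~\ref{sec:kodaira}, we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:pointed}. In Appendix~\ref{sec:balanced}, we verify the property of general rational curves on $X$ that is needed in Section~\ref{sec:estimate}.

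\section{Ruled surfaces}
\label{sec:ruled}

Let $S$ be a smooth complex projective surface, let $\pi\colon S\to B$ be a morphism onto a smooth curve of genus $g$ whose general fiber $C$ is isomorphic to $\Pp^1$, and let $\omega=K_S-\pi^*K_B$. The functor $R^1\pi_*$ is right exact and $R^1\pi_*\cO_S=0$. So, this functor kills every sheaf that is generated by sections locally over $B$. For a coherent sheaf $\cG$ on $S$, the Riemann--Roch theorem gives
\begin{equation}
\label{eq:RR}
\deg R\pi_*\cG:=\deg\pi_*\cG-\deg R^1\pi_*\cG=\ch_2(\cG)-\tfrac12c_1(\cG)\cdot\omega,
\end{equation}
where the degree of a torsion sheaf on $B$ is its length.

\begin{definition}
\label{def:admissible}
A divisor $H$ on $S$ is \emph{admissible} if $|H|$ has no base points, $H^2>0$, $H\cdot C\ge 2$, and $H\cdot E>0$ for every $(-1)$-curve $E$ contained in a fiber of $\pi$.
\end{definition}

Fix an admissible divisor $H$, and set $e=H\cdot C$.

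\begin{lemma}
\label{lemma:contraction}
There is a composition $S\to S_0$ of $\delta\ge 0$ blow downs over $B$ such that $S_0$ is a $\Pp^1$-bundle and
$$
H=H_0-\sum_{j=1}^{\delta}m_jE_j,\qquad 1\le m_j\le \frac e2,
$$
where $H_0$ is pulled back from $S_0$, and $E_1,\ldots,E_\delta$ are the total transforms of the exceptional curves.
\end{lemma}

\begin{proof}
Since $K_S\cdot C=-2$, the multiplicities of the $(-1)$-curves in a reducible fiber add up to at least $2$. So, one of them has $H$-degree at most $e/2$. Contract it. The image of $H$ is still nef, and we can repeat this until we get a $\Pp^1$-bundle. This gives $m_j\le e/2$. Since $K_S\cdot E_j=-1$, the effective divisor $E_j$ contains a $(-1)$-curve of $S$. Hence, $m_j=H\cdot E_j\ge 1$.
\end{proof}

Now, we set
$$
\beta=\sum_{j=1}^{\delta}\frac{m_j(e-m_j)}{e-1}.
$$
Then $\delta\le\beta$ and $\sum m_j\le 2\beta$. Write $\omega=\omega_0+\sum E_j$. On $S_0$, we have $\omega_0^2=0$ and $H_0\cdot\omega_0=-H_0^2/e$. Since $H_0^2=H^2+\sum m_j^2$, we get
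\begin{equation}
\label{eq:H-omega}
H\cdot\omega=-\frac{H^2}{e}+\frac{e-1}{e}\beta.
\end{equation}
Similarly, using $K_S^2=8(1-g)-\delta$ and $c_2(S)=4(1-g)+\delta$, we derive from \eqref{eq:RR} that
\begin{equation}
\label{eq:TS}
\deg R\pi_*T_S=2-2g-2\delta.
\end{equation}

For $t\in\mathbb R$, let $\{t\}$ be its fractional part. Put
$$
\varphi(t)=\{t\}\bigl(1-\{t\}\bigr)
\qquad\text{and}\qquad
\Phi(t)=\sum_{j=1}^{\delta}\varphi(tm_j).
$$

\begin{lemma}
\label{lemma:phi}
Let $\eta=a/e$, where $a$ is an integer not divisible by $e$. Then
$$
\Phi(\eta)\le\varphi(\eta)\beta
\qquad\text{and}\qquad
2\delta\le\frac{\Phi(\eta)}{\varphi(\eta)}+\beta+\frac{2\beta}{e-1}.
$$
\end{lemma}

\begin{proof}
The function $\varphi$ is even and $1$-periodic, so we may assume that $1\le a\le e/2$. For the first inequality, it is enough to check that
$$
\varphi\Big(\frac{am}{e}\Big)\le\frac{am(e-a)(e-m)}{e^2(e-1)}
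$$
for $1\le m\le e/2$. If $am\le e$, this reads $(e-am)(e-1)\le(e-a)(e-m)$, which is equivalent to $(a-1)(m-1)\ge 0$. If $am>e$, the right-hand side exceeds $1/4$, while $\varphi\le 1/4$.

Let $\delta_1$ be the number of indices $j$ with $m_j=1$. Then $\delta_1\le\Phi(\eta)/\varphi(\eta)$, and
$$
\beta\ge\delta_1+\frac{2(e-2)}{e-1}(\delta-\delta_1)\ge 2\delta-\delta_1-\frac{2\beta}{e-1}.
$$
This gives the second inequality.
\end{proof}

We say that a coherent sheaf $\cQ$ on $S$ is \emph{vertical} if it is supported on finitely many fibers of $\pi$. In this case, $c_1(\cQ)$ is an effective divisor contained in fibers, and $\chi(\cQ(L))=\chi(\cQ)+L\cdot c_1(\cQ)$ for every divisor $L$. For $\eta\in\Q$, we set
$$
\chi_\eta(\cQ)=\chi(\cQ)+\eta H\cdot c_1(\cQ).
$$
This number is additive in exact sequences, and it is an affine function of $\eta$.

From now on, we fix an integer $n\ge 2$. By $O(t)$ we denote a quantity whose absolute value is at most $t$ times a constant that depends only on $n$. All our error terms are controlled by
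$$
\Theta=\frac{H^2+\beta}{e}.
$$
The next result is a variant of Bogomolov's inequality. It is based on the classical count of jumping fibers.

\begin{lemma}
\label{lemma:jumping}
Let $\cE$ be the kernel of a surjection $\cO_S^{\oplus(n+1)}\to\cO_S(kH)$, where $1\le k\le n$. Let $a$ be an integer such that $|a-ke/n|\le n^2$ and $H^1(C,\cE|_C\otimes\cO_{\Pp^1}(a))=0$. Set $\eta=a/e$. Then the following assertions hold:
\begin{enumerate}[label=\rm(\roman*)]
\item $n\Phi(\eta)\le\frac{n+1}{n}k^2H^2+O(\Theta)$,
\item $-2\chi_\eta(\cQ)\le\frac{n+1}{n}k^2H^2+n\Phi(\eta)+O(\Theta)$ for every vertical quotient $\cQ$ of the bundle $\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a divisor $L_0$ on $S_0$ that has degree $a$ on the fibers. Then $L_0\equiv\eta H_0+bC$ for some $b\in\Q$. Let $l_1,\ldots,l_\delta$ be integers such that the numbers $\alpha_j=l_j-\eta m_j$ lie in $[-1,1]$, and let
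$$
L=L_0-\sum l_jE_j\equiv\eta H+bC-\sum\alpha_jE_j.
$$
By assumption, the sheaf $R^1\pi_*\cE(L)$ has finite length, and $\pi_*\cE(L)$ has rank $h=n(a+1)-ke=O(1)$. We claim that
\begin{equation}
\label{eq:length}
2\length R^1\pi_*\cE(L)\le\frac{n+1}{n}k^2H^2+n\sum\alpha_j(\alpha_j+1)+O(\Theta).
\end{equation}

Put $\nu=\eta-k/n=O(1/e)$ and $A=\nu H-\sum\alpha_jE_j$. Since $c_1(\cE)=-kH$ and $\ch_2(\cE)=-k^2H^2/2$, it follows from \eqref{eq:RR} that
$$
\deg R\pi_*\cE(L)=hb-\frac{n+1}{2n}k^2H^2+\frac n2A\cdot(A-\omega).
$$
By \eqref{eq:H-omega} and the inequality $\sum m_j\le 2\beta$, we have
$$
A\cdot(A-\omega)=\nu^2H^2-\nu H\cdot\omega-2\nu\sum\alpha_jm_j-\sum\alpha_j(\alpha_j+1)=-\sum\alpha_j(\alpha_j+1)+O(\Theta).
$$

Next, let $\mathcal A$ be a non-zero semistable subsheaf of $\pi_*\cO_S(L)$, and let $\Gamma$ be a general curve in $|H|$. Then $\Gamma$ is smooth and connected, and it has degree $e$ over $B$. The bundle $\pi^*\mathcal A|_\Gamma$ is semistable, and it has a non-zero map to $\cO_\Gamma(L)$. Hence, the slope of $\mathcal A$ is at most $L\cdot H/e$. Since $\pi_*\cE(L)\subset\pi_*\cO_S(L)^{\oplus(n+1)}$, we obtain
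$$
\deg\pi_*\cE(L)\le\frac{h}{e}L\cdot H=hb+O(\Theta).
$$
Subtracting $\deg R\pi_*\cE(L)$, we get \eqref{eq:length}.

If $l_j=\lfloor\eta m_j\rfloor$ for all $j$, then $\alpha_j(\alpha_j+1)=-\varphi(\eta m_j)$. Since length is non-negative, this gives (i).

To prove (ii), observe that
$$
-\chi(\cQ)-L\cdot c_1(\cQ)\le\length R^1\pi_*\cQ(L)\le\length R^1\pi_*\cE(L).
$$
Now, we choose $L$ at random: we let $l_j=\lfloor\eta m_j\rfloor+1$ with probability $\{\eta m_j\}$, and we let $l_j=\lfloor\eta m_j\rfloor$ otherwise. Then $\alpha_j$ has mean $0$, and $\alpha_j^2$ has mean $\varphi(\eta m_j)$. Since $C\cdot c_1(\cQ)=0$, the mean of $L\cdot c_1(\cQ)$ is $\eta H\cdot c_1(\cQ)$. So, averaging \eqref{eq:length} gives (ii).
\end{proof}

\section{The estimate}
\label{sec:estimate}

Let $X=\{F=0\}\subset\Pp^n$ be a smooth hypersurface of degree $d$, where $2\le d\le n-2$, and let $\iota=n+1-d$. Then $\iota\ge 3$. Consider two vector bundles of rank $n$ on $X$:
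$$
M=\ker\bigl(\cO_X^{\oplus(n+1)}\to\cO_X(1)\bigr)
\qquad\text{and}\qquad
M'=\ker\bigl(\cO_X^{\oplus(n+1)}\to\cO_X(d-1)\bigr),
$$
where the first map is given by the coordinates, and the second one is given by the partial derivatives of $F$. The Euler sequence gives a surjection $M'(1)\to T_X$. For a positive integer $e$, we set
$$
a_1=\lfloor e/n\rfloor+dn
\qquad\text{and}\qquad
a_2=(d-1)\lfloor e/n\rfloor+dn.
$$

\begin{definition}
A morphism $u\colon\Pp^1\to X$ of degree $e$ is \emph{almost balanced} if
$$
H^1\bigl(u^*M\otimes\cO_{\Pp^1}(a_1)\bigr)=H^1\bigl(u^*M'\otimes\cO_{\Pp^1}(a_2)\bigr)=0.
$$
\end{definition}

\begin{remark}
\label{remark:free}
If $u$ is almost balanced, then every summand of $u^*T_X$ has degree at least $e-a_2-1=\iota e/n+O(1)$. In particular, $u^*T_X$ is ample for $e\gg 0$.
\end{remark}

The following result is proved in Appendix~\ref{sec:balanced}.

\begin{lemma}
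\label{lemma:balanced}
Suppose that $e$ is large in terms of $n$, and $X$ is general. Then $R_e(X)$ is non-empty and irreducible, and its general member is almost balanced.
\end{lemma}

We say that $X$ is \emph{generic} if the coefficients of $F$ are algebraically independent over $\Q$. Generic hypersurfaces are Zariski dense in the space of all hypersurfaces, and they are conjugate under $\mathrm{Aut}(\C)$. So, Lemma~\ref{lemma:balanced} applies to each of them.

For the rest of this section, we assume that $X$ is generic, and $e$ is large in terms of $n$. Let $\pi\colon S\to B$ be as in Section~\ref{sec:ruled}, and let $f\colon S\to X$ be a morphism such that
\begin{itemize}
\item the pull back $H$ of the hyperplane class is admissible,
\item the restriction of $f$ to a general fiber $C$ is almost balanced of degree $e$.
\end{itemize}
We write $\cO_S(j)=\cO_S(jH)$. Since $f$ is generically finite onto its image, the map $T_S\to f^*T_X$ is injective. Put $N=f^*T_X/T_S$ and $N_{\Pp}=f^*T_{\Pp^n}/T_S$. Then there is an exact sequence
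$$
0\longrightarrow N\longrightarrow N_{\Pp}\longrightarrow\cO_S(d)\longrightarrow 0.
$$

\begin{lemma}
\label{lemma:variation}
The pull back map $H^0(\Pp^n,\cO_{\Pp^n}(d))\to H^0(S,\cO_S(d))$ lifts to a linear map
$$
\sigma\colon H^0\bigl(\Pp^n,\cO_{\Pp^n}(d)\bigr)\longrightarrow H^0(S,N_{\Pp}).
$$
\end{lemma}

\begin{proof}
Let $G$ be a form of degree $d$. Since $X$ is generic, there is a derivation $\partial$ of the field $\C$ such that $\partial F=-G$, where $\partial$ acts on the coefficients. Make the base change along the ring homomorphism $\mathrm{id}+\varepsilon\partial\colon\C\to\C[\varepsilon]/(\varepsilon^2)$. We obtain a first order deformation of $S$ together with a morphism to the hypersurface $\{F-\varepsilon G=0\}$ that extends $f$. Over an affine open subset of $S$, the deformation of $S$ is trivial, so this morphism is given by a section of $f^*T_{\Pp^n}$ whose image in $\cO_S(d)$ is $f^*G$. Another trivialization changes this section by a section of $T_S$. Hence, we get a global section of $N_{\Pp}$ that lifts $f^*G$. It remains to apply this to a basis of the space of forms.
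\end{proof}

This is the only place where we use that $X$ is generic rather than general. It has the following consequence.

\begin{lemma}
\label{lemma:generation}
Let $\cQ$ be a vertical quotient of $N$. Then there is a homomorphism $(f^*M)^{\oplus(d-1)}\to\cQ$ whose cokernel $\cQ'$ satisfies $R^1\pi_*\cQ'=0$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset B$ be the finite set over which $\cQ$ is supported. Let $x$ and $y$ be general linear forms on $\Pp^n$, let $P$ be a general linear combination of the partial derivatives of $F$, and let $Z=\{f^*x=0\}\subset S$. Then $\Sigma$ has an open neighborhood $U\subset B$ over which $Z$ is finite, and over which neither $f^*y$ nor $f^*P$ vanishes on $Z$.

Set $V=H^0(\Pp^n,\cO_{\Pp^n}(1))$ and $u_i=x^iy^{d-1-i}$ for $1\le i\le d-1$. Consider the homomorphisms
$$
\psi_i\colon V\otimes\cO_S\longrightarrow N_{\Pp},\qquad z\longmapsto\sigma(u_iz).
$$
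The composition of $\psi_i$ with $N_{\Pp}\to\cO_S(d)$ is the evaluation map $V\otimes\cO_S\to\cO_S(1)$ followed by multiplication by $u_i$. Thus, $\psi_i(f^*M)\subset N$. Let $\overline N$ and $\overline N_{\Pp}$ be the quotients of $N$ and $N_{\Pp}$ by $\sum\psi_i(f^*M)$. The maps $\psi_i$ give a homomorphism $(f^*M)^{\oplus(d-1)}\to\cQ$ whose cokernel is a quotient of $\overline N$. So, it is enough to show that $R^1\pi_*\overline N$ vanishes on $U$.

Each $\psi_i$ induces a map $\cO_S(1)\to\overline N_{\Pp}$. Together with the Euler sequence, these maps give a surjection
$$
\cG=\cO_S(1)^{\oplus(n+1)}\oplus\cO_S(1)^{\oplus(d-1)}\longrightarrow\overline N_{\Pp}.
$$
The induced map $\cG\to\cO_S(d)$ is given by the partial derivatives of $F$ and by $u_1,\ldots,u_{d-1}$. Its kernel $\cK$ surjects onto $\overline N$. Since $R^1\pi_*\cG=0$, the sheaf $R^1\pi_*\cK$ is the cokernel of $\pi_*\cG\to\pi_*\cO_S(d)$. Let us check that the latter map is surjective on $U$.

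Over $U$, the forms $x$ and $y$ give exact sequences
$$
0\longrightarrow\cO_S(j-1)\longrightarrow\cO_S(j)^{\oplus 2}\longrightarrow\cO_S(j+1)\longrightarrow 0,
$$
and $R^1\pi_*\cO_S(j-1)=0$ for $j\ge 1$. Hence, the monomials of degree $d-2$ in $x$ and $y$, multiplied by $\pi_*\cO_S(1)$, generate $\pi_*\cO_S(d-1)$. So, the image of $\pi_*\cG$ contains $x\cdot\pi_*\cO_S(d-1)$, which is the kernel of the restriction map $\pi_*\cO_S(d)\to\pi_*\cO_Z(d)$. On the other hand, $\pi_*\cO_S(1)\to\pi_*\cO_Z(1)$ is surjective, because $R^1\pi_*\cO_S=0$, and multiplication by $P$ is an isomorphism $\cO_Z(1)\to\cO_Z(d)$ over $U$. Thus, the image of $\pi_*\cG$ surjects onto $\pi_*\cO_Z(d)$, and we are done.
\end{proof}

Now, we let
$$
\eta_1=\frac{a_1}{e}=\frac1n+O\Big(\frac1e\Big),\qquad
\eta_2=\frac{a_2}{e}=\frac{d-1}{n}+O\Big(\frac1e\Big),\qquad
\gamma=\frac{\Phi(\eta_1)}{\varphi(\eta_1)},\qquad
w=\frac{\iota}{\iota+1}.
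$$
Lemma~\ref{lemma:jumping} applies to $f^*M$ with $(k,\eta)=(1,\eta_1)$, and it applies to $f^*M'$ with $(k,\eta)=(d-1,\eta_2)$. By Lemma~\ref{lemma:phi}, we have
\begin{equation}
\label{eq:Phi}
0\le\gamma\le\beta,\qquad
n\Phi(\eta_1)=\frac{n-1}{n}\gamma+O(\Theta),\qquad
n\Phi(\eta_2)\le\frac{\iota(d-1)}{n}\beta+O(\Theta).
\end{equation}
Moreover, Lemmas~\ref{lemma:phi} and \ref{lemma:jumping}(i) give
\begin{equation}
\label{eq:gamma}
2\delta\le\gamma+\beta+O(\Theta)
\qquad\text{and}\qquad
\gamma\le\frac{n+1}{n-1}H^2+O(\Theta).
\end{equation}

\begin{lemma}
\label{lemma:R1}
The sheaf $R^1\pi_*N$ has finite length $\ell$, and
$$
2\ell\le\frac{(d-1)(n+1)}{\iota+1}H^2+\frac{w(d-1)}{n}\bigl((n-1)\gamma+\beta\bigr)+O(\Theta).
$$
\end{lemma}

\begin{proof}
Let $N_0$ be the image of $\pi^*\pi_*N\to N$, and let $\cQ=N/N_0$. By Remark~\ref{remark:free}, the sheaf $\cQ$ is vertical. Since $R^1\pi_*N_0=0$ and $\pi_*N_0=\pi_*N$, we have $\pi_*\cQ=0$ and $R^1\pi_*\cQ=R^1\pi_*N$. Thus, $\ell=-\chi(\cQ)$.

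By Lemma~\ref{lemma:generation}, the sheaf $\cQ$ has a filtration whose factors are $\cQ'$ and $d-1$ vertical quotients of $f^*M$. We have $\chi_{\eta_1}(\cQ')\ge 0$, because $R^1\pi_*\cQ'=0$, $\eta_1>0$ and $H$ is nef. So, Lemma~\ref{lemma:jumping}(ii) and \eqref{eq:Phi} give
\begin{equation}
\label{eq:first}
-2\chi_{\eta_1}(\cQ)\le\frac{d-1}{n}\bigl((n+1)H^2+(n-1)\gamma\bigr)+O(\Theta).
\end{equation}
On the other hand, $\cQ(-H)$ is a quotient of $f^*M'$. Hence, in the same way, we get
\begin{equation}
\label{eq:second}
-2\chi_{\eta_2-1}(\cQ)\le\frac{d-1}{n}\bigl((d-1)(n+1)H^2+\iota\beta\bigr)+O(\Theta).
\end{equation}
Since $\eta_2-1=-\iota/n+O(1/e)$, there is $w'=w+O(1/e)$ in $(0,1)$ such that $w'\eta_1+(1-w')(\eta_2-1)=0$. Then
$$
\chi(\cQ)=w'\chi_{\eta_1}(\cQ)+(1-w')\chi_{\eta_2-1}(\cQ).
$$
Now, we add \eqref{eq:first} and \eqref{eq:second} with the weights $w'$ and $1-w'$. Replacing $w'$ by $w$ on the right-hand side costs $O(\Theta)$. Since $\iota+d-1=n$ and $(1-w)\iota=w$, we obtain the required inequality.
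\end{proof}

\begin{corollary}
\label{cor:estimate}
Suppose that $n\ge 8$ and $d+2\le n\le d^2-d-2$. Then there are $c>0$ and $e_0$, which depend only on $n$, such that for $e\ge e_0$ one has
$$
\deg\pi_*N\le 2g-2-cH^2.
$$
\end{corollary}

\begin{proof}
We have $c_1(f^*T_X)=\iota H$ and $2\ch_2(f^*T_X)=(n+1-d^2)H^2$. So, \eqref{eq:RR}, \eqref{eq:H-omega} and \eqref{eq:TS} give
$$
2(\deg\pi_*N-2g+2)=2\ell-(d^2-n-1)H^2-\iota\beta+4\delta+O(\Theta).
$$
Apart from the term $2\ell$, this is the canonical class formula of \cite{StarrKodaira,deJongStarrDivisor}. Note that
$$
d^2-n-1-\frac{(d-1)(n+1)}{\iota+1}=w(d^2-d-n-1).
$$
Therefore, it follows from Lemma~\ref{lemma:R1} and the first inequality in \eqref{eq:gamma} that
\begin{equation}
\label{eq:total}
2(\deg\pi_*N-2g+2)\le-w(d^2-d-n-1)H^2+p\gamma-q\beta+O(\Theta),
\end{equation}
where
$$
p=2+\frac{w(d-1)(n-1)}{n}
\qquad\text{and}\qquad
q=\iota-2-\frac{w(d-1)}{n}.
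$$
We have $q>0$, because $\iota\ge 3$. We also have $p-q=w(d+2-\iota+4/\iota)$. We claim that
\begin{equation}
\label{eq:numerical}
w(d^2-d-n-1)>\frac{n+1}{n-1}\max\{0,p-q\}.
\end{equation}
Indeed, the number $d^2-d-n-1=d^2-2d-\iota$ is positive by assumption, and $\frac{n+1}{n-1}\le\frac97$. So, it is enough to check that
$$
7(d^2-2d-\iota)-9\Big(d+2-\iota+\frac4\iota\Big)=(7d^2-23d-18)+\Big(2\iota-\frac{36}{\iota}\Big)>0.
$$
Since $d^2-d-2\ge 8$, we have $d\ge 4$. If $d=4$, then $\iota\ge 5$, and both summands are positive. If $d\ge 5$, the first summand is at least $42$, and the second one is at least $-6$. This proves \eqref{eq:numerical}.

By \eqref{eq:numerical}, there is $\epsilon\in(0,q)$, which depends only on $n$, such that
$$
w(d^2-d-n-1)\ge\epsilon+\frac{n+1}{n-1}\max\{0,p-q+\epsilon\}.
$$
Since $\gamma\le\beta$, we have $p\gamma-q\beta\le(p-q+\epsilon)\gamma-\epsilon\beta$. Now, the second inequality in \eqref{eq:gamma} shows that the right-hand side of \eqref{eq:total} is at most
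$$
-\epsilon(H^2+\beta)+O\Big(\frac{H^2+\beta}{e}\Big).
$$
Thus, we can take $c=\epsilon/4$ for all sufficiently large $e$.
\end{proof}

\section{The Kodaira dimension}
\label{sec:kodaira}

Let $n$, $d$, $c$, $e_0$ be as in Corollary~\ref{cor:estimate}, let $X$ be generic, and let $e\ge e_0$. Let $R^\circ\subset R_e(X)$ be the open subset of almost balanced curves. It is dense by Lemma~\ref{lemma:balanced}, and it is smooth by Remark~\ref{remark:free}. Choose a smooth projective compactification $Y$ of $R^\circ$ such that the Chow form defines a morphism from $Y$ to a projective space, and let $D$ be the pull back of the hyperplane class. Then $D$ is big, and $|D|$ has no base points.

\begin{lemma}
\label{lemma:moving}
Let $\mathcal B\subset Y\times T$ be a smooth family of connected projective curves over a smooth variety $T$, and let $B$ be its fiber over a general point $t\in T$. Suppose that the image of the tangent space $T_{T,t}$ in $H^0(B,N_{B/Y})$ generates the normal bundle $N_{B/Y}$. Then $K_Y\cdot B\ge cD\cdot B$.
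\end{lemma}

\begin{proof}
The family dominates $Y$, so $B$ meets $R^\circ$. Pull back the universal curve from $R^\circ$, take the closure in $\mathcal B\times X$, and resolve its singularities. We get a smooth variety $\mathcal S$ with morphisms to $\mathcal B$ and $X$. Since $t$ is general, $\mathcal S\to T$ is smooth over $t$. Let $S'$ be its fiber over $t$, and let $f'\colon S'\to X$ be the induced morphism. Its image is a surface. Contracting, one after another, the $(-1)$-curves that lie in the fibers of $S'\to B$ and are mapped to points of $X$, we obtain the following commutative diagram:
$$
\xymatrix{
S'\ar@{->}[dr]\ar@{->}[rr]_{\mu}\ar@/^1pc/[rrrr]^{f'} && S\ar@{->}[dl]^{\pi}\ar@{->}[rr]_{f} && X\\
&B&&&}
$$
where $\pi$ and $f$ satisfy the assumptions of Section~\ref{sec:estimate}. For a general linear subspace $\Lambda\subset\Pp^n$ of codimension $2$, the cycles that meet $\Lambda$ form a divisor in $|D|$, whose restriction to $B$ is $\pi_*f^*\Lambda$. Hence, $D\cdot B=H^2$.

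Let $C$ be the fiber of $\pi$ over a general point $b\in B$. Then $N|_C=N_{C/X}/(T_{B,b}\otimes\cO_C)$. Since $H^1(C,\cO_C)=0$, we have
$$
H^0(C,N|_C)=H^0(C,N_{C/X})/T_{B,b}=T_{Y,b}/T_{B,b}.
$$
This identifies $N_{B/Y}$ with $\pi_*N$ over a dense open subset of $B$.

Take $\xi\in T_{T,t}$. Lift it locally on $S'$ to a section of $T_{\mathcal S}|_{S'}$, and apply the differential of $\mathcal S\to X$. Two lifts differ by a section of $T_{S'}$, so we get a global section of $f'^*T_X/T_{S'}$, and hence a global section of its quotient $\mu^*N$. Applying $R\mu_*$ to the exact sequence $0\to\mu^*T_S\to f'^*T_X\to\mu^*N\to 0$, we see that $\mu_*\mu^*N=N$. Thus, $\xi$ gives a global section of $\pi_*N$. Under the above identification, it agrees with the section of $N_{B/Y}$ given by $\xi$.

These sections generate $N_{B/Y}$. So, the identification extends to an injective homomorphism from $N_{B/Y}$ to the quotient of $\pi_*N$ by its torsion. Both sheaves have the same rank, so Corollary~\ref{cor:estimate} gives
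$$
2g-2-K_Y\cdot B=\deg N_{B/Y}\le\deg\pi_*N\le 2g-2-cD\cdot B,
$$
as required.
\end{proof}

In particular, $Y$ does not contain free rational curves, so it is not uniruled. To show that $K_Y$ is big, we need a result of Birkar, Cascini, Hacon and M\textsuperscript{c}Kernan \cite{BCHM}. Namely, if $(Y,\Delta)$ is a projective klt pair and $K_Y+\Delta$ is a big $\Q$-divisor, then there is a birational map $\phi\colon Y\dashrightarrow W$ to a normal projective variety such that $\phi^{-1}$ does not contract divisors, and $\phi_*(K_Y+\Delta)$ is an ample $\Q$-Cartier divisor that has the same volume as $K_Y+\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First, suppose that $X$ is generic. Set $r=\dim Y$. Let $s>0$ be a rational number such that $K_Y+sD$ is big. Since $|D|$ has no base points, there is an effective divisor $\Delta\sim_{\Q}sD$ such that $(Y,\Delta)$ is klt. Let $\phi\colon Y\dashrightarrow W$ be as above, and let $A=\phi_*(K_Y+sD)$. Then $\phi^{-1}$ is an open embedding away from a closed subset of codimension at least $2$ in $W$.

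Take a sufficiently divisible $k>0$, and let $B$ be the intersection of $r-1$ general divisors in $|kA|$. Then $B$ avoids this closed subset, so we can consider it as a smooth curve in $Y$. Its normal bundle is generated by the deformations of these divisors. Hence, Lemma~\ref{lemma:moving} gives
$$
k^{r-1}A^r=(K_Y+sD)\cdot B\ge cD\cdot B\ge ck^{r-1}(D^r)^{\frac1r}(A^r)^{\frac{r-1}{r}},
$$
where the last step is the Khovanskii--Teissier inequality for the nef pull backs of $D$ and $A$ to a common resolution of $Y$ and $W$. Thus, we have
$$
\vol(K_Y+sD)=A^r\ge c^rD^r>0.
$$
Let $s_0\ge 0$ be the infimum of all such $s$. Since the volume is continuous, $K_Y+s_0D$ is big. Since bigness is an open condition, we must have $s_0=0$. So, $R_e(X)$ is of general type.

Finally, a generic hypersurface is obtained by extension of scalars from the generic fiber of the universal hypersurface over $\Q$. The generic fiber of the relative space of curves is therefore geometrically irreducible and of general type. A smooth projective model of it, together with a birational pluricanonical map, spreads out over a dense open subset of the base. This proves the assertion for general $X$.
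\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pointed}]
Let $R_{e,m}$ be the irreducible variety that parametrizes curves in $R_e(X)$ with $m$ marked points. If $e\gg 0$, then the evaluation map $R_{e,m}\to X^m$ is dominant by Remark~\ref{remark:free}, and its fibers have positive dimension. The irreducible components of its general fibers embed into $R_e(X)$, and they form a covering family of subvarieties. A general member of such a family in a variety of general type is again of general type, so we are done by Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Almost balanced curves}
\label{sec:balanced}

Normal bundles and restricted tangent bundles of rational curves on general hypersurfaces have been studied by Coskun and Riedl \cite{CoskunRiedl}, Ran \cite{Ran}, and Mioranci \cite{Mioranci}. Lemma~\ref{lemma:balanced} is a weak statement of the same kind about the bundles $M$ and $M'$. In this appendix, we prove it directly. As in \cite{CoskunRiedl}, we start with a rational normal curve.

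Let $C_0\subset\Pp^n$ be the rational normal curve given by $x_i=s^{n-i}t^i$. For a form $F$ that vanishes on $C_0$, we consider $\nabla F|_{C_0}$ as a vector of binary forms. A \emph{syzygy} of $F$ of degree $j$ is a vector $v\in H^0(\cO_{\Pp^1}(j))^{\oplus(n+1)}$ such that $v\cdot\nabla F|_{C_0}=0$.

\begin{lemma}
\label{lemma:normal-curve}
For every $d\in\{2,\ldots,n\}$, there is a form $F$ of degree $d$ that vanishes on $C_0$ such that the map
$$
\nabla F|_{C_0}\colon\cO_{\Pp^1}^{\oplus(n+1)}\longrightarrow\cO_{\Pp^1}\bigl((d-1)n\bigr)
$$
is surjective, and its kernel is $\cO_{\Pp^1}(1-d)^{\oplus n}$.
\end{lemma}

\begin{proof}
It is enough to find $F$ without non-zero syzygies of degree $d-2$. Indeed, after the twist by $\cO_{\Pp^1}(d-2)$, both spaces of global sections have dimension $(n+1)(d-1)$. So, the map between them is then bijective, which implies that the map of sheaves is surjective, and the twisted kernel has no cohomology.

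For $d=2$, we take $F=\sum_{0\le i\le n/2}c_ix_ix_{n-i}$, where the $c_i$ are non-zero numbers whose sum is zero. This quadric is smooth, and $C_0$ spans $\Pp^n$, so $F$ has no non-zero constant syzygies.

Now, let $d\ge 3$, and let $F'$ be a form of degree $d-1$ with the required property. Its syzygies of degree $d-2$ form a vector space $\Sigma$ of dimension $n$. The affine cones over the tangent lines of $C_0$ form a subbundle $\cO_{\Pp^1}(1-n)^{\oplus 2}\subset\cO_{\Pp^1}^{\oplus(n+1)}$, whose twist by $\cO_{\Pp^1}(d-2)$ has no non-zero sections. Therefore, if $0\ne v\in\Sigma$ and $z\in C_0$ is a general point, then $v(z)$ does not lie in the cone over the tangent line at $z$. Since $C_0$ is cut out by quadrics, there is a quadric $Q$ containing $C_0$ such that $v(z)\cdot\nabla Q(z)\ne 0$. Repeating this, we find distinct points $z_1,\ldots,z_n\in C_0$ and quadrics $Q_1,\ldots,Q_n$ containing $C_0$ such that the functionals $v\mapsto v(z_j)\cdot\nabla Q_j(z_j)$ are linearly independent on $\Sigma$.

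Let $\lambda$ be a non-zero linear form that vanishes at all points $z_j$, and let $\lambda_j$ be a linear form that vanishes at $z_i$ if and only if $i\ne j$. Put $G=\sum\lambda_j^{d-2}Q_j$ and $F=\lambda F'+\varepsilon G$. On the vectors of degree $d-2$, the map $v\mapsto v\cdot\nabla F|_{C_0}$ is given by a square matrix $A_0+\varepsilon A_1$, where
$$
A_0(v)=\lambda\,v\cdot\nabla F'|_{C_0}
\qquad\text{and}\qquad
A_1(v)=\sum\lambda_j^{d-2}\,v\cdot\nabla Q_j|_{C_0}.
$$
The kernel of $A_0$ is $\Sigma$, and all forms in its image vanish at $z_1,\ldots,z_n$. So, by construction, $A_1$ maps $\ker A_0$ isomorphically onto $\operatorname{coker}A_0$. Hence, $A_0+\varepsilon A_1$ is invertible for general $\varepsilon\in\C$.
\end{proof}

\begin{corollary}
\label{cor:normal-curve}
A general hypersurface $X\subset\Pp^n$ of degree $d\in\{2,\ldots,n\}$ contains a rational normal curve on which $M$ and $M'$ restrict to $\cO_{\Pp^1}(-1)^{\oplus n}$ and $\cO_{\Pp^1}(1-d)^{\oplus n}$, respectively.
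\end{corollary}

\begin{proof}
Consider the scheme of pairs $(F,x)$ such that $F(x)=0$, where $F$ is a form of degree $d$, and $x$ is a vector of $n+1$ linearly independent binary forms of degree $n$. At the pair given by Lemma~\ref{lemma:normal-curve}, the differential of $F(x)$ with respect to $x$ is surjective, because $H^1(\cO_{\Pp^1}(n+1-d))=0$. So, the projection $(F,x)\mapsto F$ is smooth at this point. Since the property in Lemma~\ref{lemma:normal-curve} is open, we get the assertion about $M'$. Finally, the restriction of $M$ is the kernel of the evaluation map for $\cO_{\Pp^1}(n)$, which has no cohomology.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:balanced}]
Write $e=kn+j$, where $k\ge 1$ and $0\le j<n$. Let $\Gamma_1\simeq\Pp^1$ be a cover of degree $k$ of the curve given by Corollary~\ref{cor:normal-curve}. If $j=0$, we let $\Gamma=\Gamma_1$. Otherwise, we choose a line in $X$ that meets this curve, which is possible because $X$ is covered by lines. Then we let $\Gamma$ be the nodal union of $\Gamma_1$ with a cover $\Gamma_2\simeq\Pp^1$ of degree $j$ of this line. In both cases, we get a stable map $u\colon\Gamma\to X$ of genus $0$ and degree $e$.

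If $j=0$, then $u$ is almost balanced. If $j>0$, let $L$ be the line bundle on $\Gamma$ that has degree $k$ on $\Gamma_1$ and degree $dn$ on $\Gamma_2$, and let $L'$ be the line bundle that has degrees $(d-1)k$ and $dn$ on these components. Their total degrees are $a_1$ and $a_2$. The bundles $u^*M\otimes L$ and $u^*M'\otimes L'$ are trivial on $\Gamma_1$. They are globally generated on $\Gamma_2$, since the Koszul complexes show that $M(1)$ and $M'(d-1)$ are globally generated. Hence, we have
$$
H^1(\Gamma,u^*M\otimes L)=H^1(\Gamma,u^*M'\otimes L')=0.
$$

By the main theorem of \cite{RiedlYang}, the Kontsevich space $\overline{\mathcal M}_{0,0}(X,e)$ is irreducible for general $X$ and $d\le n-2$. So, $u$ is a limit of maps from $\Pp^1$. After an \'etale base change, $L$ and $L'$ extend to this family. By semicontinuity, a general member of $\overline{\mathcal M}_{0,0}(X,e)$ is almost balanced. If $e\gg 0$, this map is very free by Remark~\ref{remark:free}. Since $\dim X\ge 3$, it is an embedding by \cite[Theorem~II.3.14]{Kollar}, and the lemma follows.
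\end{proof}

\end{document}
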